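\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\begin{document}

\title[$W^*$-superrigidity of isotropic simple groups]
{$W^*$-superrigidity of isotropic simple groups over fields and domains}
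\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a perfect field that is neither finitely generated nor
algebraic over a finite field, and let $G$ be an adjoint absolutely
simple $K$-group of $K$-rank at least two. We prove that every group
$\Gamma$ between $G(K)^+$ and $G(K)$ is $W^*$-superrigid: each
isomorphism of $L\Gamma$ with the von Neumann algebra of an arbitrary
discrete group comes from a group isomorphism, a character, and a
unitary. Examples are the simple discrete groups
$\PSL_n(\overline{\mathbb Q})$, $\PSL_n(\mathbb R)$, and
$\PSL_n(\mathbb C)$ for $n\geq3$. The same holds for adjoint
Chevalley and twisted Chevalley groups of relative rank at least two
over every domain containing $\mathbb Z[1/2]$ whose fraction field
is not finitely generated.

The main step is a Borel--Tits theorem for von Neumann couplings
between such groups. We construct algebraic hulls of subgroups inside
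a noncommutative coupling, use them to obtain a quantum isomorphism
of Tits buildings, and show that this isomorphism is classical.
\end{abstract}

\maketitle

\section*{Introduction}

The isomorphism theorems for Chevalley groups and their twisted forms
recover the coefficients and the root system from the abstract group
$\Gamma$. The group von Neumann algebra $L\Gamma$, generated by the
left translations $u_g$ on $\ell^2(\Gamma)$, usually retains much less.
For example, the groups $\PSL_n(\overline{\mathbb F}_p)$ are locally
finite, so all of them give the hyperfinite $\mathrm{II}_1$ factor,
whatever $n$ and $p$ are.

We show that over most other fields nothing is lost. The factor
$L\Gamma$ determines $\Gamma$ among all discrete groups, and with it
the field and the algebraic group. The proof treats all isotropic
forms of rank at least two at once, and it also applies to groups
over integral domains.

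\subsection*{Main results}

Our standing assumptions are the following: $K$ is a perfect field
that is not finitely generated as a field, and $G$ is an adjoint
absolutely simple $K$-group of $K$-rank at least two.
Let $G(K)^+$ be the subgroup generated by the $K$-points of the
unipotent radicals of the parabolic $K$-subgroups.
The theorems concern the \emph{big} subgroups of $G(K)$, introduced in
Definition~\ref{def:big}. By Proposition~\ref{prop:examples}, they
include two families.

\step{\textup{(I)} Groups over fields.}
If $K$ is not algebraic over a finite field, every $\Gamma$ with
$G(K)^+\leq\Gamma\leq G(K)$ is big.

\step{\textup{(II)} Groups over domains.}
Consider a split type of rank at least two, or one of the types
$$
 {}^2A_\ell\ (\ell\geq3),\qquad {}^2D_\ell\ (\ell\geq4),\qquad
 {}^2E_6,\qquad {}^3D_4.
$$
Let $D\supseteq\mathbb Z[1/2]$ be a domain whose fraction field is not
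finitely generated. Let $\theta$ be an automorphism of $D$ whose
order, $1$, $2$, or $3$, is that of the twist.
Put $K=\operatorname{Frac}(D^\theta)$, and let $G$ be the corresponding
quasi-split adjoint $K$-group. Every subgroup of $G(K)$ containing
the adjoint elementary group $E(D)$ is big. In particular, $E(D)$
and the full adjoint group $G(D)$ are big.

\begin{maintheorem}[$W^*$-superrigidity]
\label{thm:superrigid}
Let $\Gamma\leq G(K)$ be big, and let $\Lambda$ be any discrete group,
with canonical unitaries $(v_s)_{s\in\Lambda}$. For every
$*$-isomorphism $\pi:L\Gamma\to L\Lambda$ there are a group isomorphism
$\delta:\Gamma\to\Lambda$, a character $\chi:\Gamma\to\mathbb T$,
and a unitary $w\in L\Lambda$ such that
$$
        \pi(u_g)=\chi(g)\,w\,v_{\delta(g)}\,w^*
        \qquad(g\in\Gamma).
$$
\end{maintheorem}

We deduce this from a statement that covers both isomorphisms of
group factors and measure equivalence. Following \cite{IPR}, a
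\emph{coupling} of countable groups $\Gamma,\Gamma'$ is a von Neumann
algebra $\cM$ with a faithful normal semifinite trace $\Tr$ and
commuting trace-preserving actions of $\Gamma$ and $\Gamma'$, each
having a fundamental domain of finite trace. A \emph{fundamental
domain} is a projection whose translates have sum $1$.
We assume that $\cM$ has separable predual. The coupling is
\emph{factorial} if the fixed algebra $\cM^{\Gamma\times\Gamma'}$
is a factor. Commutative factorial couplings are the ergodic
measure equivalence couplings.

Let $(K',G')$ be a second pair satisfying the standing assumptions.
An isomorphism $G(K)\to G'(K')$ is \emph{standard} if it equals
$\psi\circ\sigma_*$, where $\sigma:K\to K'$ is a field isomorphism and
$\psi:{}^\sigma G\to G'$ is a bijective $K'$-isogeny.
In characteristic zero, $\psi$ is an isomorphism.

\begin{maintheorem}[Rigidity of couplings]
\label{thm:coupling}
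Let $K,K'$ be countable, let $\Gamma\leq G(K)$ and $\Gamma'\leq G'(K')$
be big, and let $\cM$ be a factorial coupling of $\Gamma$ and $\Gamma'$.
Then there is a standard isomorphism $\delta:G(K)\to G'(K')$ such that
$\delta(\Gamma)$ is commensurable with $\Gamma'$.
Moreover, there is a nonzero projection $p\in\cM$ of finite trace,
commuting with $\cM^{\Gamma\times\Gamma'}$, such that for
$(\gamma,\lambda)\in\Gamma\times\Gamma'$
$$
 (\gamma,\lambda)p=p\ \text{ if }\lambda=\delta(\gamma),\qquad
 (\gamma,\lambda)p\perp p\ \text{ otherwise}.
$$
\end{maintheorem}

\begin{maincorollary}
\label{cor:main}
Let $\Gamma,\Gamma'$ be as in Theorem~\ref{thm:coupling}, and let $t>0$.
\begin{enumerate}
\item
The factor $L\Gamma$ is isomorphic to the amplification $(L\Gamma')^t$
if and only if $t=1$ and $\Gamma'=\delta(\Gamma)$ for a standard
isomorphism $\delta$. In particular, $L\Gamma$ has trivial
fundamental group.
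\item
$\Out(L\Gamma)\simeq\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma)$,
and every automorphism of $\Gamma$ is the restriction of a standard one.
\item
In family~\textup{(II)}, if $D,D'$ are integrally closed and
$L(E(D))\simeq L(E'(D'))$, then the types agree and $D\simeq D'$.
\end{enumerate}
\end{maincorollary}

For instance, the factors $L(\PSL_n(\overline{\mathbb Q}))$, $n\geq3$,
are pairwise nonisomorphic, and
$$
 \Out\bigl(L(E_8(\overline{\mathbb Q}))\bigr)
        \simeq\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q).
$$
The twisted groups $E(D)$ are perfect, so the list of their
automorphisms in \cite{BM} also describes all automorphisms of
$L(E(D))$ modulo inner ones.

Some hypothesis on $K$ is necessary. Both theorems fail for
$\PSL_n(\overline{\mathbb F}_p)$. Theorem~\ref{thm:coupling} fails for
$\SL_3(\mathbb Q)$, which is coupled with itself by the Haar measure
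of its adelic group. We do not decide whether
Theorem~\ref{thm:superrigid} holds over finitely generated or
imperfect fields.

\subsection*{Relation to earlier work}

Abstract isomorphisms of isotropic simple groups over fields were
classified by Borel and Tits \cite{BT73}. Over commutative rings, see
Bunina \cite{Bu} for Chevalley groups and Gvozdevsky \cite{Gv} for
isotropic group schemes. Our starting point was the classification by
Bunina and Makadiya \cite{BM} of the automorphisms of twisted Chevalley
groups. All these results begin with an isomorphism of groups.
For adjoint groups over the fields and domains above, we need only
an isomorphism of factors, or a coupling.

The rigidity theory of group factors goes back to Connes \cite{Co}.
The first $W^*$-superrigid groups, due to Ioana, Popa, and Vaes
\cite{IPV}, are generalized wreath products. Later examples include
left-right wreath products \cite{BV}, amalgams \cite{CI}, and
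wreath-like products with property~(T) \cite{CIOS}.
Property~(T) alone is not sufficient, by examples of OpenAI and of
Zhou; see \cite{Zh}. A classification of finite-index bimodules between
arbitrary ICC group factors and factors of property~(T) lattices over
local fields of characteristic zero has recently been announced;
see the survey \cite{CK}. We do not use that result.
Our groups are not finitely generated, so they are not such lattices,
and the analogue of Theorem~\ref{thm:coupling} is false for lattices.
We know of no earlier example of an infinite simple $W^*$-superrigid
group.

Several ideas in the proof are borrowed. Passing to a self-coupling
is due to Furman \cite{Fu}, and mapping a coupling to the isomorphisms
of a simplicial complex is Kida's strategy for mapping class groups
\cite{Ki}; compare \cite{HI} for graph products of von Neumann algebras.
Algebraic hulls of cocycles were introduced by Zimmer \cite{Zi}, and
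their propagation along commuting subgroups is developed in \cite{BF}.
Our hulls are built from a form of Popa's intertwining \cite{Po}.
The last step uses the comultiplication and the height theorem of
\cite{IPV}.

\subsection*{Idea of the proof}

Fix a coupling of $\Gamma$ and $\Gamma'$. To each subgroup
$A\leq\Gamma$ we attach its \emph{hull} $H_A$. Informally, it is the
smallest algebraic subgroup of $G'$ into which $A$ intertwines.
Formally, it is a partition of unity in $\cM$ indexed by algebraic
subgroups. Hulls of nested subgroups commute, and normal subgroups
have normal hulls.

\step{Proper hulls.}
A subgroup of $\Gamma$ with property~(T) intertwines into the points
of $G'$ over a finitely generated subfield. If unipotent subgroups had
hull $G'$, this intertwining would spread through the parabolic
subgroups to all of $\Gamma$. This is impossible, and it is the only
step where we use that $K'$ is not finitely generated.

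\step{Parabolic subgroups.}
A counting argument on the lines of an abelian unipotent subgroup
shows that hulls of parabolic subgroups are not reductive.
They therefore lie in parabolic subgroups of $G'$. We obtain a matrix
of projections indexed by the vertices of the two Tits buildings.
It is a quantum isomorphism of graphs; see \cite{RV} for this notion.

\step{Commutativity.}
The hull of a split torus forces the entries belonging to its
apartment to commute. Convexity extends this to the whole building.
Tits' theorem on isomorphisms of buildings then supplies the field
isomorphism.

\smallskip
Section~\ref{sec:prelim} contains the group theory, and
Section~\ref{sec:hulls} constructs hulls. Sections~\ref{sec:parabolic}
and~\ref{sec:building} prove Theorem~\ref{thm:coupling}.
Section~\ref{sec:factors} proves Theorem~\ref{thm:superrigid} and
Corollary~\ref{cor:main}.

\section{Preliminaries and big subgroups}
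\label{sec:prelim}

This section is purely algebraic. Algebraic groups are reduced.
Since $K$ is perfect, intersections, normalizers, and unipotent
radicals of $K$-subgroups are $K$-subgroups.

\subsection{Parabolic subgroups and the Tits building}

A \emph{parabolic} means a proper parabolic $K$-subgroup.
The parabolics are the simplices of the Tits building $\cB$, a thick
irreducible spherical building of rank at least two. It is a connected
flag complex. Its \emph{vertices} are the maximal parabolics and its
\emph{chambers} are the minimal ones. Inclusions between parabolics
always refer to subgroups. Write $U_P$ for the unipotent radical of
$P$, and $P^+$ for the algebraic subgroup generated by the $U_C$ with
$C\subseteq P$ a chamber. Thus $U_P\subseteq P^+$.

For a maximal $K$-split torus $S$, let $\Phi$ be the relative root
system, $U_\alpha$ the relative root subgroups, and $\Sigma$ the
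apartment consisting of the parabolics that contain $S$.
The groups $U_\alpha(K)$ generate $G(K)^+$, which is normal in $G(K)$
and transitive on chambers. We use \cite{BT65,AB} for the basic
theory, together with three theorems.

\begin{enumerate}
\item[(G1)]
A connected nonreductive $K$-subgroup $M$ lies in a parabolic $Q$ with
$R_u(M)\subseteq U_Q$. In a reductive $K$-group, every connected
unipotent $K$-subgroup lies in the unipotent radical of a minimal
parabolic $K$-subgroup \cite[Section~3]{BT71}.
\item[(G2)]
There is a split simple $K$-subgroup $G_0$ with maximal torus $S$ and
root system $\Phi_0=\{\beta\in\Phi\mid2\beta\notin\Phi\}$
\cite[Th\'eor\`eme~7.2]{BT65}. We denote its root subgroups by
$X_\beta=x_\beta(\mathbb G_a)$.
\item[(G3)]
For two pairs $(K,G)$ and $(K',G')$, every simplicial isomorphism
$\cB\to\cB'$ is induced by a standard isomorphism $G(K)\to G'(K')$
\cite[Theorem~5.8]{Ti}.
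\end{enumerate}

\begin{lemma}
\label{lem:parabolic}
Let $P,Q$ be parabolics and $M$ a connected $K$-subgroup.
\begin{enumerate}
\item If $P^+\subseteq Q$, then $P\subseteq Q$.
\item If $P$ is a vertex and $P^+\subseteq M\ne G$, then $M\subseteq P$.
\item If $U_P\subseteq M\subseteq P$, then no nontrivial connected
subnormal subgroup of $M$ is reductive.
\item If $M$ is nonreductive and lies in exactly two vertices, then
these vertices are adjacent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A chamber $C\subseteq P$ shares a maximal split torus $S$ with $Q$.
Hence $C=Z_G(S)U_C\subseteq Q$, and these chambers generate $P$.

(2) By (G1) and (1), it suffices to show that $M$ is nonreductive.
Suppose that it is reductive, and take a chamber $C\subseteq P$.
The group $U_C$ is maximal among connected unipotent $K$-subgroups,
so it is the unipotent radical of a minimal parabolic $K$-subgroup
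of $M$. Hence $U_C\cap gU_Cg^{-1}=1$ for some $g\in M(K)$.
The chambers $C$ and $gCg^{-1}$ are then opposite, and their unipotent
radicals generate $G$. This contradicts $M\ne G$.

(3) Let $N_0\lhd\dots\lhd N_m=M$ be connected, with $N_0$ reductive.
Let $T$ be a maximal torus of $N_0$, and put $U_i=(U_P\cap N_i)^\circ$.
Then $U_0=1$, and $T$ acts trivially on $U_{i+1}/U_i$.
Since $T$ is a torus, $U_{i+1}=U_iZ_{U_{i+1}}(T)$.
By induction $T$ centralizes $U_P$. The absolute roots occurring in
$U_P$ generate the root lattice, and $G$ is adjoint. Thus $T=1$
and $N_0=1$.

(4) Let $P_1,P_2$ be the vertices, and take $Q$ from (G1).
If $Q=P_1\cap P_2$, we are done. Otherwise we may assume $Q=P_1$.
Then $U_{P_1}\cap P_2\ne1$, so the vertices are not opposite.
Write $P_i=P(\lambda_i)$ with $\lambda_1,\lambda_2$ linearly
independent cocharacters of one maximal split torus.
For large $n$, the parabolic $P(n\lambda_1+\lambda_2)$ contains
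$P_1\cap P_2$ and is properly contained in $P_1$.
It therefore lies in a vertex adjacent to $P_1$. That vertex contains
$M$, so it is $P_2$.
\end{proof}

\subsection{Big subgroups}

Fix a $K$-embedding $G\subseteq\SL_n$ and a subring $R\subseteq K$
with fraction field $K$. The letters $I,J$ denote nonzero ideals
of $R$. For a $K$-subgroup $V$, put
$$
        V(I):=\{g\in V(K)\mid g-1\in M_n(I)\},
$$
and put $\mathbb G_a(I)=I$. Let $f:V_1\times\dots\times V_m\to V$ be
a $K$-morphism of varieties between such groups, with $f(1,\dots,1)=1$.
Clearing denominators gives, for each $I$, an ideal $J$ with
\begin{equation}
\label{eq:continuity}
        f\bigl(V_1(J)\times\dots\times V_m(J)\bigr)\subseteq V(I).
\end{equation}
A connected unipotent $K$-group $V$ is $K$-isomorphic to an affine
space, so $V(I)$ is Zariski dense in $V$.

\begin{definition}
\label{def:big}
A subgroup $\Gamma\leq G(K)$ is \emph{big} if the following hold for
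some such ring $R$.
\begin{enumerate}
\item[(B1)] For every connected unipotent $K$-subgroup $V$, there is
an $I$ with $V(I)\subseteq\Gamma$.
\item[(B2)] For some maximal $K$-split torus $S$, the group
$\Gamma\cap S$ is Zariski dense in $S$.
\item[(B3)] Some subgroup of $\Gamma$ with property~(T) has infinite
intersection with some $U_P$.
\end{enumerate}
\end{definition}

By (B1), the Zariski closure of $\Gamma\cap P$ contains $P^+$, and
$\Gamma$ is Zariski dense in $G$. Since $G$ is connected and adjoint,
finite-index subgroups of $\Gamma$ have trivial centralizer.
Thus $\Gamma$ has infinite conjugacy classes (ICC), and $L\Gamma$ is
a factor.

The next lemma is a standard localization statement; compare \cite{PS}.

\begin{lemma}
\label{lem:elementary}
If $\operatorname{char}K=0$, the group
$E_I:=\langle U_\alpha(I)\mid\alpha\in\Phi\rangle$ satisfies
\textup{(B1)} for every $I$.
\end{lemma}

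\begin{proof}
For a chamber $C\in\Sigma$, the variety $U_C$ is a product of root
subgroups, so \eqref{eq:continuity} gives $U_C(J)\subseteq E_I$ for
some $J$. Every connected unipotent $K$-subgroup lies in a
$G(K)^+$-conjugate of $U_C$. It therefore suffices to find, for
$g\in U_\alpha(K)$ and any $I$, an ideal $J$ with
$gE_Jg^{-1}\subseteq E_I$.

If $\beta\notin\mathbb Q\alpha$, then $U_\alpha$ and $U_\beta$ lie in
a common $U_C$, and $gU_\beta(J)g^{-1}\subseteq E_I$ for some $J$.
So we need only show, for every nondivisible $\alpha$ and every $I$,
that the group
$$
 E_I^\alpha:=\langle U_\beta(I)\mid\beta\notin\mathbb Q\alpha\rangle
$$
contains some $U_\alpha(J)$.

Let $\mathfrak m$ be the sum of the root spaces $\mathfrak g_\beta$
with $\beta\notin\mathbb Q\alpha$. Then
$\mathfrak m+[\mathfrak m,\mathfrak m]$ is a nonzero ideal of the simple
Lie algebra $\mathfrak g$. Hence
$\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$ has a basis of brackets
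$[x_k,y_k]$ of root vectors in $\mathfrak m$.
The commutator of $\exp(sx_k)$ and $\exp(ty_k)$ is a product, in any
prescribed order, of root elements $\exp(s^it^jz_{kij})$ with
$i,j\geq1$ and $z_{k11}=[x_k,y_k]$. The root of $z_{kij}$ lies in
$\mathbb Q\alpha$ only for $i=j$. For $s,t$ in a suitable ideal,
we obtain
$$
 q_k(s,t):=\exp(st[x_k,y_k])\exp(s^2t^2z_{k22})\in E_I^\alpha.
$$
Here $z_{k22}\in\mathfrak g_{2\alpha}$, and $z_{k22}=0$ if
$[x_k,y_k]\in\mathfrak g_{2\alpha}$. For fixed $s\ne0$, the map
$(t_k)\mapsto\prod_kq_k(s,t_k)$ is triangular, hence a $K$-isomorphism
from an affine space onto $U_\alpha$. Apply \eqref{eq:continuity} to
its inverse.
\end{proof}

\begin{proposition}
\label{prop:examples}
The groups in families \textup{(I)} and \textup{(II)} are big.
\end{proposition}

\begin{proof}
Simply connected Chevalley groups of rank at least two over
$\mathbb Z$ or $\mathbb F_p[t]$ are lattices in higher-rank simple
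groups over local fields, so they have property~(T)
\cite[Chapter~1]{BHV}. In family~(I), take $R=K$; then (B1) follows
from (G1). The group $G(K)^+$ contains the image of the $K$-points of
the simply connected cover of $G_0$. This gives (B2). It also gives
(B3), since $K$ contains $\mathbb Z$ or $\mathbb F_p[t]$.

In family~(II), take $R=D^\theta$. The ring $D$ contains a $K$-basis
of its fraction field, so the root coordinates of
\cite[Section~1.2]{BM} and \eqref{eq:continuity} give
$E_I\subseteq E(D)$ for some $I$. Lemma~\ref{lem:elementary} yields
(B1). The root elements with parameters in $\mathbb Z[1/2]$ belong to
the split subgroup fixed by the diagram automorphism, which has $S$
as a maximal torus. They generate the image of the corresponding
simply connected Chevalley group over $\mathbb Z[1/2]$.
This gives (B3), and the values of the coroots at $2$ give (B2).
\end{proof}

\subsection{Convex sets of chambers}

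A set of chambers is \emph{convex} if it contains every minimal
gallery between two of its members. The following lemma is needed
only when $R\ne K$.

\begin{lemma}
\label{lem:convex}
Let $C\in\Sigma$ be a chamber. A convex set $\cC$ containing the
chambers of $g\Sigma$ for all $g\in U_C(I)$ contains every chamber.
\end{lemma}

\begin{proof}
\step{A criterion for equality.}
Let $\cC_1\subseteq\cC_2$ be convex. Call $c\in\cC_1$ \emph{saturated}
if it has an opposite in $\cC_1$ and, on each panel of $c$, the two
sets have the same chambers, at least three in number.
We claim that $\cC_1=\cC_2$ if a saturated chamber $c$ exists.

A convex set is closed under projection onto the panels that it meets,
and projections between opposite panels are mutually inverse
bijections. Hence every opposite of $c$ in $\cC_1$ is saturated.
Let $d\in\cC_1$ be adjacent to $c$. Choose a third chamber of $\cC_1$
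on their common panel, and project it onto an opposite panel meeting
$\cC_1$. The result lies in $\cC_1$ and is opposite to both $c$ and $d$.
Thus $d$ is saturated. Both sets are connected by galleries, and the
claim follows.

\step{Root elements.}
Suppose that $g\in U_\alpha(K)$ and $g\Sigma\subseteq\cC$.
We claim that $g\cC=\cC$. Every panel of $\Sigma$ lies on the wall of
a positive root, so it has at least three chambers in $\cC$.
Since $\cB$ is irreducible of rank at least two, the half-apartment
fixed by $U_\alpha$ contains a chamber $c$ with no panel on its
boundary. The element $g$ fixes every chamber adjacent to $c$.
As $g\Sigma\subseteq\cC\cap g\cC$, the chamber $c$ is saturated for
both inclusions $\cC\cap g\cC\subseteq\cC$ and
$\cC\cap g\cC\subseteq g\cC$. This proves the claim.

\step{The stabilizer of $\cC$.}
Let $\beta\in\Phi_0$ be positive, and choose $J$ with
$x_\beta(J)\subseteq U_C(I)$. For $0\ne t\in J$, the element
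$$
        w(t)=x_{-\beta}(-t^{-1})\,x_\beta(t)\,x_{-\beta}(-t^{-1})
$$
interchanges the half-apartments $h_\pm$ fixed by $U_{\pm\beta}$.
Thus $x_{-\beta}(t^{-1})$ fixes $h_-$ and sends $h_+$ to
$x_\beta(t)h_-\subseteq\cC$. By the preceding step, $w(t)$ stabilizes
$\cC$. So do the elements $w(t)w(s)^{-1}=\beta^\vee(t/s)$, which
exhaust $\beta^\vee(K^\times)$.
By \eqref{eq:continuity}, this torus conjugates each element of
$U_\alpha(K)$ into $U_\alpha(I)$ when $\alpha$ is a positive multiple
of $\beta$. Hence $U_C(K)$ stabilizes $\cC$. Finally, $U_C(K)\Sigma=\cB$.
\end{proof}

\section{Algebraic hulls in a coupling}
\label{sec:hulls}

Until the end of Section~\ref{sec:building}, we keep the hypotheses of
Theorem~\ref{thm:coupling}. We first attach an intertwining projection
to each pair of subgroups, and then assemble these projections into
hulls. Every construction has a counterpart with $\Gamma$ and
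$\Gamma'$ interchanged.

\subsection{Traces on fixed algebras}

Let $p'$ be a fundamental domain of finite trace for $\Gamma'$.
For $\Lambda\leq\Gamma'$, summing its translates over representatives
of $\Lambda\backslash\Gamma'$ gives a fundamental domain $q$ for
$\Lambda$. Put
$$
        \Tr_\Lambda(x):=\Tr(qxq)\qquad(x\in\cM^\Lambda_+).
$$
For two fundamental domains $q_1,q_2$ and $x\in\cM^\Lambda$,
$$
 \|xq_1\|_2^2=\sum_{\lambda\in\Lambda}\|(\lambda q_2)xq_1\|_2^2
 =\sum_{\lambda\in\Lambda}\|q_2x(\lambda^{-1}q_1)\|_2^2=\|x^*q_2\|_2^2.
$$
Thus $\Tr_\Lambda$ is a faithful normal trace independent of $q$, and
is therefore $\Gamma$-invariant. It is semifinite, since the
projections $\sum_{\lambda\in\Lambda t}\lambda p'$, $t\in\Gamma'$, have
trace $\Tr(p')$. The trace $\Tr_{\Gamma'}$ is finite.
For $\Lambda\leq\Lambda_1$, the definition gives
\begin{equation}
\label{eq:sum}
 \Tr_{\Lambda_1}\Bigl(\sum_{\lambda\in\Lambda_1/\Lambda}\lambda x\Bigr)
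        =\Tr_\Lambda(x)\qquad(x\in\cM^\Lambda_+).
\end{equation}
If the right side is finite, the sum belongs to $L^1(\cM^{\Lambda_1})$.

\subsection{Intertwining projections}

For $A\leq\Gamma$ and $\Lambda\leq\Gamma'$, define
$$
 F(A,\Lambda):=\sup\{y\in\cM^{A\times\Lambda}\mid
        y\text{ is a projection},\ \Tr_\Lambda(y)<\infty\}.
$$
Denote the counterpart, defined with $\Tr_A$, by $F'(\Lambda,A)$.
The projection $F(A,\Lambda)$ is central in $\cM^{A\times\Lambda}$.
It dominates the support of every $A$-invariant element of
$L^1(\cM^\Lambda)$ or $L^2(\cM^\Lambda)$. Also $F(A,\Gamma')=1$ and
$$
 (\gamma,\lambda)F(A,\Lambda)
        =F(\gamma A\gamma^{-1},\lambda\Lambda\lambda^{-1}).
$$

Let $\mathcal F$ be the von Neumann algebra generated by all the
projections $F$ and $F'$. It commutes with
$\cM^{\Gamma\times\Gamma'}$, so factoriality gives
\begin{equation}
\label{eq:ergodic}
        \mathcal F^{\Gamma\times\Gamma'}=\mathbb C.
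\end{equation}
Part (2) of the next lemma is an analogue of the intersection
principle for intertwining in \cite{Va}.

\begin{lemma}
\label{lem:F}
Let $A,A_i,B\leq\Gamma$ and $\Lambda,\Lambda_i\leq\Gamma'$.
\begin{enumerate}
\item $F(A,\Lambda)$ decreases in $A$ and increases in $\Lambda$.
It is unchanged when either group is replaced by a finite-index subgroup.
\item $F(A,\Lambda_1)F(A,\Lambda_2)=F(A,\Lambda_1\cap\Lambda_2)$.
\item If $A\leq B$, then $F(B,\Lambda_1)$ commutes with $F(A,\Lambda_2)$.
\item If $A_1$ and $A_2$ commute, then
$F(A_1,\Lambda)F(A_2,\Lambda)=F(A_1A_2,\Lambda)$.
\item If $[A:A\cap B]=\infty$, then $F(A,\Lambda)F'(\Lambda,B)=0$.
In particular, $F(A,1)=0$ if $A$ is infinite, and
$F(\Gamma,\Lambda)=0$ if $[\Gamma':\Lambda]=\infty$.
\item If a projection $z\in\cM^{A\times\Lambda}$ has pairwise
orthogonal translates $\lambda z$, $\lambda\in\Gamma'/\Lambda$, then
$z\leq F(A,\Lambda)$.
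\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity in $A$ is clear. Monotonicity in $\Lambda$ and assertion
(6) follow from \eqref{eq:sum}. Passing to a finite-index subgroup of
$\Lambda$ multiplies the trace by the index. For a finite-index
subgroup of $A$, sum over the finitely many translates.
This proves (1).

(2) Put $\Lambda_0=\Lambda_1\cap\Lambda_2$, and take projections
$y_i\in\cM^{A\times\Lambda_i}$ with $\Tr_{\Lambda_i}(y_i)<\infty$.
Let $z_m$ be the spectral projection of
$\sum_{\lambda\in\Gamma'/\Lambda_2}\lambda y_2$ for the interval $[0,m]$.
It is $A\times\Gamma'$-invariant, and $z_m\uparrow1$.
The element $x=y_1z_my_2z_my_1$ belongs to $\cM^{A\times\Lambda_0}$.
Since $\Lambda_1/\Lambda_0$ embeds in $\Gamma'/\Lambda_2$,
$$
        \sum_{\lambda\in\Lambda_1/\Lambda_0}\lambda x\leq my_1.
$$
By \eqref{eq:sum}, $\Tr_{\Lambda_0}(x)<\infty$. Hence
$(1-F(A,\Lambda_0))y_1z_my_2=0$. Letting $m\to\infty$ and taking
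suprema gives $(1-F(A,\Lambda_0))F(A,\Lambda_1)F(A,\Lambda_2)=0$.
Now use monotonicity.

(3) By (1) and (2),
$F(B,\Lambda_1)F(A,\Lambda_2)=F(B,\Lambda_1)F(A,\Lambda_0)$.
This is self-adjoint, because $F(A,\Lambda_0)$ is central in
$\cM^{A\times\Lambda_0}$, which contains $F(B,\Lambda_1)$.

(4) Both projections $F(A_i,\Lambda)$ are $A_1A_2$-invariant, so they
commute. Suppose that the invariant projection
$z=F(A_1,\Lambda)F(A_2,\Lambda)-F(A_1A_2,\Lambda)$ is nonzero.
Choose projections $y_i\leq z$ in $\cM^{A_i\times\Lambda}$, of finite
$\Lambda$-trace, with $y_1y_2\ne0$. Let $x$ be the orthogonal
projection of $y_2$ onto the $A_1$-invariant vectors of
$L^2(\cM^\Lambda)$. Then $x$ is $A_1A_2$-invariant, $x=zxz$, and
$\langle x,y_1\rangle=\langle y_2,y_1\rangle>0$.
Its support is nonzero and lies under both $z$ and
$F(A_1A_2,\Lambda)$, a contradiction.

(5) Take projections $y\in\cM^{A\times\Lambda}$ and
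$y'\in\cM^{B\times\Lambda}$ with $\Tr_\Lambda(y)$ and $\Tr_B(y')$
finite. Let $z_m$ be the spectral projection of
$\sum_{\gamma\in\Gamma/B}\gamma y'$ for $[0,m]$, and put
$x=yz_my'z_my\in\cM^\Lambda$. Then $\sum_{a\in A/(A\cap B)}ax\leq my$.
The infinitely many summands have equal $\Lambda$-trace, so $x=0$.
Letting $m\to\infty$ gives $yy'=0$.
The two special cases follow from $F'(1,1)=1$ and, by symmetry,
from $F'(\Gamma',\Gamma)=1$.
\end{proof}

\subsection{Hulls}

An \emph{observable} $X$ with values in a countable set is a family of
pairwise orthogonal projections $[X=d]$ with sum $1$.
We call $d$ a \emph{value} of $X$ if $[X=d]\ne0$.
Countably many commuting observables can be viewed as functions on
one measure space. For a condition on these functions, square brackets
denote the projection on which it holds. We say that the condition
holds if that projection is $1$.

The group $G'$ has countably many $K'$-subgroups $M$.
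For $A\leq\Gamma$, define the \emph{hull} $H_A$ by
$$
 [H_A=M]:=F(A,\Gamma'\cap M)-\sup_{N\subsetneq M}F(A,\Gamma'\cap N).
$$
By Lemma~\ref{lem:F}(2), these projections are pairwise orthogonal.
Noetherian induction gives
$$
        [H_A\subseteq M]=F(A,\Gamma'\cap M).
$$
In particular, $H_A$ is an observable. It satisfies
$$
 (\gamma,\lambda)[H_A=M]=[H_{\gamma A\gamma^{-1}}=\lambda M\lambda^{-1}].
$$
Hulls of subgroups of $\Gamma'$ are denoted by $H'$. For algebraic
subgroups $P\subseteq G$ and $M\subseteq G'$, we abbreviate
$H_P=H_{\Gamma\cap P}$ and $H'_M=H'_{\Gamma'\cap M}$.
Write $\overline A{}^\circ$ for the identity component of the Zariski
closure of $A$.

\begin{lemma}
\label{lem:hull}
Let $A,B\leq\Gamma$.
\begin{enumerate}
\item The values of $H_A$ are connected, and they are nontrivial if
$A$ is infinite. Moreover, $H_\Gamma=G'$.
\item Let $X$ be a $B$-invariant, $\Gamma'$-equivariant observable
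whose values are $K'$-subgroups of $G'$. Then
$[X=M]\leq[H_B\subseteq N_{G'}(M)]$.
\item If $A\leq B$, then $H_A$ commutes with $H_B$ and
$H_A\subseteq H_B$. If $A$ is normal or subnormal in $B$, then so is
$H_A$ in $H_B$.
\item For every $K'$-subgroup $M$,
$[H_A\subseteq M]\leq[\overline A{}^\circ\subseteq H'_M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:F}(1),(5) and the density of
$\Gamma'$. For (2), apply Lemma~\ref{lem:F}(6) to $[X=M]$ and
$\Lambda=\Gamma'\cap N_{G'}(M)$.
The first assertion of (3) is Lemma~\ref{lem:F}(1),(3). If $A\lhd B$,
apply (2) to $X=H_A$. The hulls along a subnormal chain commute
pairwise, so this can be iterated.
For (4), if $N$ is a $K$-subgroup not containing
$\overline A{}^\circ$, then $A\cap N$ has infinite index in $A$.
Lemma~\ref{lem:F}(5) gives $[H_A\subseteq M][H'_M\subseteq N]=0$.
\end{proof}

\section{Recognition of parabolic subgroups}
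\label{sec:parabolic}

We show that hulls of parabolics are proper, and then that they match
the vertices of the two buildings. Both steps use the following
observation. If $A$ is an infinite subgroup of the nilpotent group
$\Gamma\cap U_P$, then $A$ is subnormal in $\Gamma\cap P$.
By Lemma~\ref{lem:hull},
\begin{equation}
\label{eq:subnormal}
 H_A\text{ is a nontrivial connected subnormal subgroup of }H_P.
\end{equation}

\subsection{Hulls of parabolics are proper}

\begin{proposition}
\label{prop:proper}
For every parabolic $P$ of $G$, we have $[H_P=G']=0$.
\end{proposition}

\begin{proof}
Since $G'$ is simple, \eqref{eq:subnormal} gives $[H_A=G']=[H_P=G']$
for every infinite $A\leq\Gamma\cap U_P$.
For parabolics $Q\subseteq P$ we have $U_P\subseteq U_Q$, so
$[H_Q=G']=[H_P=G']$. As $\cB$ is connected, this projection does not
depend on $P$. It is then $\Gamma\times\Gamma'$-invariant, and equals
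$0$ or $1$ by \eqref{eq:ergodic}. Suppose that it is $1$.

\step{Subfields.}
Write $K'$ as an increasing union of finitely generated fields $K_n$
over which $G'$ is defined, and put $\Lambda_n=\Gamma'\cap G'(K_n)$.
Let $\lambda\in\Gamma'$. If $\Lambda_n\cap\lambda\Lambda_n\lambda^{-1}$
is Zariski dense, conjugation by $\lambda^{-1}$ sends a dense set of
$K_n$-points to $K_n$-points. It is therefore defined over $K_n$, and
$\lambda\in\Lambda_n$ because $G'$ is adjoint. Thus
\begin{equation}
\label{eq:malnormal}
 \Lambda_n\cap\lambda\Lambda_n\lambda^{-1}
 \text{ is not Zariski dense for }\lambda\in\Gamma'\setminus\Lambda_n.
\end{equation}
By (B1), $\Gamma'$ contains a group $x_\beta(I)$, and $I$ generates the
field $K'$. This field is not finitely generated, so
$\Lambda_n\ne\Gamma'$. By \eqref{eq:malnormal}, $\Lambda_n$ has
infinite index in $\Gamma'$.

\step{Propagation.}
Let $B\leq\Gamma$ have infinite intersection with some $U_P$.
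Then $H_B=G'$. By \eqref{eq:malnormal} and Lemma~\ref{lem:F}(2), the
translates of $F(B,\Lambda_n)$ by $\Gamma'/\Lambda_n$ are pairwise
orthogonal. If $B\lhd B_1$, then $F(B,\Lambda_n)$ is $B_1$-invariant,
so Lemma~\ref{lem:F}(1),(6) give $F(B,\Lambda_n)=F(B_1,\Lambda_n)$.
Iterating, we obtain
$$
        F(A,\Lambda_n)=F(\Gamma\cap P,\Lambda_n)
$$
for every infinite $A\leq\Gamma\cap U_P$.
As before, this projection is independent of $P$, hence
$\Gamma$-invariant. By Lemma~\ref{lem:F}(6),(5), it lies under
$F(\Gamma,\Lambda_n)=0$.

\step{Property~\textup{(T)}.}
The projections $\xi_n=\sum_{\lambda\in\Lambda_n}\lambda p'$ increase
to $1$. In $L^2(\cM^{\Lambda_n})$ we have $\|\xi_n\|_2^2=\Tr(p')$ and
$$
 \langle\gamma\xi_n,\xi_n\rangle=\Tr\bigl(p'(\gamma\xi_n)p'\bigr)
        \longrightarrow\Tr(p')\qquad(\gamma\in\Gamma).
$$
For large $n$, the subgroup in (B3) therefore has a nonzero invariant
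vector in $L^2(\cM^{\Lambda_n})$. Its infinite intersection $A$ with
some $U_P$ satisfies $F(A,\Lambda_n)\ne0$, a contradiction.
\end{proof}

\subsection{Hulls of unipotent subgroups}

\begin{proposition}
\label{prop:nonreductive}
There are a vertex $P$ and an infinite subgroup $A\leq\Gamma\cap U_P$
such that $H_A$ has a nonreductive value.
\end{proposition}

\begin{proof}
Suppose that all these hulls are reductive. We show that conjugate
long root subgroups then have a common hull, which must be normal
in $G'$.

\step{Limits of hulls.}
The ring $R$ is countable, so it has a decreasing sequence of nonzero
ideals $I_n$ such that each nonzero ideal contains some $I_n$.
Let $V\ne1$ be a connected $K$-subgroup of $U_P$, for some vertex $P$.
The hulls of the infinite groups $\Gamma\cap V(I_n)$ commute and
decrease. By Noetherianity they are pointwise eventually constant.
Call the limit $H^\infty_V$, so that
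$$
 [H^\infty_V\subseteq M]=\sup_n\,[H_{\Gamma\cap V(I_n)}\subseteq M].
$$
For $R=K$ this is just $H_V$. Its values are nontrivial, connected,
and reductive, and they are proper by Proposition~\ref{prop:proper}.
By \eqref{eq:continuity}, the construction is
$\Gamma\times\Gamma'$-equivariant.

Let $W\subseteq U_P$ be a vector group. If $V\subseteq W$, then
Lemma~\ref{lem:hull}(3) shows in the limit that $H^\infty_V$ commutes
with $H^\infty_W$ and is normal in it. If $W$ is the sum of lines
$V_1,V_2,V_3$, then \eqref{eq:continuity} and Lemma~\ref{lem:F}(4) give
\begin{equation}
\label{eq:three}
 [H^\infty_W\subseteq N]=\prod_{i=1}^3[H^\infty_{V_i}\subseteq N],
\end{equation}
with commuting factors.

\step{Linked roots.}
Call two long roots $\beta,\beta'\in\Phi_0$ \emph{linked} if their
angle is $\pi/3$, or if $\Phi_0$ has type $C_r$, $r\geq2$, and they are
orthogonal. Outside type $C_r$, the long roots form an irreducible
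simply laced system of rank at least two. Hence any two long roots
are joined by a chain of links. In the two cases, put respectively
$$
\begin{aligned}
 W&=X_\beta X_{\beta'},&\eta&=\beta-\beta',\\
 W&=X_\beta X_{(\beta+\beta')/2}X_{\beta'},&\qquad\eta&=(\beta-\beta')/2.
\end{aligned}
$$
Choose a positive system in which $\beta$ is highest and $\beta'$ is
positive. A simple root occurring in $\beta'$ defines a vertex $P$
with $W\subseteq U_P$.

The group $\SL_2$ attached to $\eta$ acts on the vector group $W$ as on
$K^2$, or as on symmetric $2\times2$ matrices. The conjugates of
$X_\beta$ under $\SL_2(K)$ are lines $V_i$, $i\in\mathbb P^1(K)$.
They include $X_{\beta'}$, and any three of them span $W$.
By (B1), every $i$ has an infinite orbit under $\Gamma\cap X_\eta$ or
under $\Gamma\cap X_{-\eta}$.

\step{Counting.}
We claim that $H^\infty_{V_i}=H^\infty_W$ for all $i$.
Let $\mathcal O$ be a $\Gamma'$-conjugacy class of pairs $(N,M)$ of
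connected $K'$-subgroups, with $M$ reductive and $N$ a proper normal
subgroup of $M$. The identity component of $N_{G'}(M)$ normalizes each
simple factor of $M$ and centralizes its central torus, so it
normalizes $N$. Hence each $M$ occurring in $\mathcal O$ occurs in the
same finite number $m$ of pairs. Put
$$
 x_i=\sum_{(N,M)\in\mathcal O}[H^\infty_{V_i}\subseteq N]\,[H^\infty_W=M]
        \in\cM^{\Gamma'}_+.
$$
For a fixed pair, the summands with different $i$ are commuting
projections. Any three have product zero by \eqref{eq:three}, so their
sum is at most $2[H^\infty_W=M]$. Therefore $\sum_ix_i\leq2m$.
The finite trace $\Tr_{\Gamma'}(x_i)$ is constant along the infinite
orbits found above, so $x_i=0$ for all $i$. As $\mathcal O$ was
arbitrary, the claim follows.

\step{A normal subgroup.}
The argument applies to $gG_0g^{-1}$ for every $g\in G(K)$.
Thus the observable $Y(g):=H^\infty_{gX_\beta g^{-1}}$ does not depend
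on the long root $\beta$. An element $x\in U_\alpha(K)$ centralizes
$X_\beta$ when $\beta$ is the highest root of a positive system
containing $\alpha$. Hence $Y(gx)=Y(g)$, and $Y$ is constant on $G(K)^+$.

Consequently, $Y(1)$ is invariant under $B=\Gamma\cap G(K)^+$.
This is an infinite normal subgroup of $\Gamma$, so $H_B=G'$ by
Lemma~\ref{lem:hull}(1),(3). By Lemma~\ref{lem:hull}(2), every value of
$Y(1)$ is normal in $G'$. These values are nontrivial, connected, and
proper, which contradicts simplicity.
\end{proof}

\subsection{The matrix of projections}

For vertices $P$ of $\cB$ and $P'$ of $\cB'$, put
$$
        e(P,P'):=[H_P\subseteq P'].
$$
Then $(\gamma,\lambda)e(P,P')=e(\gamma P,\lambda P')$, where the groups
act on their buildings by conjugation.

\begin{proposition}
\label{prop:magic}
We have $e(P,P')=[H'_{P'}\subseteq P]$. Each row and each column of the
matrix $(e(P,P'))$ consists of pairwise orthogonal projections with
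sum $1$. For a vertex $P$, every infinite subgroup of $\Gamma\cap U_P$
has nonreductive hull.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:hull}(4), then Proposition~\ref{prop:proper} with
Lemma~\ref{lem:parabolic}(2), and repeat with the groups interchanged:
\begin{multline*}
 [H_P\subseteq P']\leq[P^+\subseteq H'_{P'}]\leq[H'_{P'}\subseteq P]\\
 \leq[P'^+\subseteq H_P]\leq[H_P\subseteq P'].
\end{multline*}
All these projections are therefore equal. By
Lemma~\ref{lem:parabolic}(1), the entries of a row are orthogonal.
By (G1), their sum is
$$
        z_P=[H_P\text{ is nonreductive}].
$$
Let $A\leq\Gamma\cap U_P$ be infinite. Connected subnormal subgroups of
reductive groups are reductive. On $e(P,P')$ we have
$U_{P'}\subseteq H_P\subseteq P'$. Thus \eqref{eq:subnormal} and
Lemma~\ref{lem:parabolic}(3) give $z_P=[H_A\text{ is nonreductive}]$.

For adjacent vertices $P_1,P_2$, the group $U_{P_1}\cap U_{P_2}$
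contains a highest root subgroup, so $z_{P_1}=z_{P_2}$.
Hence $z_P$ is independent of $P$ and invariant. It is nonzero by
Proposition~\ref{prop:nonreductive}, so it is $1$ by \eqref{eq:ergodic}.
The assertion about columns follows by symmetry.
\end{proof}

\section{The isomorphism of buildings}
\label{sec:building}

Write $\Theta(P)$ for the observable with $[\Theta(P)=P']=e(P,P')$.
We show that $\Theta$ respects adjacency and galleries, and then that
all these observables commute.

\subsection{Chambers and galleries}

\begin{lemma}
\label{lem:fixed}
For $A\leq\Gamma$ and a vertex $P'$,
$$
        [H_A\subseteq P']=\sum_{P\supseteq\overline A{}^\circ}e(P,P'),
$$
where $P$ runs over vertices. The hull $H_A$ commutes with each term.
\end{lemma}

\begin{proof}
If $P\supseteq\overline A{}^\circ$, then $A\cap P$ has finite index in
$A$. By Lemma~\ref{lem:F}(1),(3), the projection $e(P,P')$ commutes
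with $H_A$ and lies under $[H_A\subseteq P']$.
For the other vertices, $e(P,P')=F'(\Gamma'\cap P',\Gamma\cap P)$ is
orthogonal to $[H_A\subseteq P']$ by Lemma~\ref{lem:F}(5).
The column has sum $1$.
\end{proof}

\begin{lemma}
\label{lem:adjacent}
If $P_1,P_2$ are adjacent vertices, then $\Theta(P_1)$ and
$\Theta(P_2)$ commute and are adjacent vertices of $\cB'$.
\end{lemma}

\begin{proof}
Put $Q=P_1\cap P_2$, let $M$ be a value of $H_Q$, and put $z=[H_Q=M]$.
The normal subgroup $\Gamma\cap U_{P_1}$ of $\Gamma\cap Q$ has
nonreductive hull, so $M$ is nonreductive.
By Lemmas~\ref{lem:fixed} and~\ref{lem:parabolic}(1), $z$ commutes with
both observables, and
$$
 ze(P_1,P')+ze(P_2,P')=
 \begin{cases}z,&M\subseteq P',\\0,&\text{otherwise}.\end{cases}
$$
Summing over $P'$ shows that $M$ lies in exactly two vertices
$P_1',P_2'$. They are adjacent by Lemma~\ref{lem:parabolic}(4).
Comparing row and column sums gives
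$$
 ze(P_1,P_1')=ze(P_2,P_2'),\qquad ze(P_1,P_2')=ze(P_2,P_1').
$$
This proves the lemma under $z$. Now sum over $M$.
\end{proof}

Let $C$ be a chamber with vertices $P_1,\dots,P_r$, indexed by type.
The observables $\Theta(P_i)$ commute and form a simplex of $\cB'$.
By symmetry the two ranks are equal, so they form a chamber.
For each type $j$ of $\cB'$ we get
$$
        \sum_{i=1}^r[\Theta(P_i)\text{ has type }j]=1.
$$
Comparing this identity for adjacent chambers shows that
$[\Theta(P)\text{ has type }j]$ depends only on the type of $P$.
It is therefore invariant, and equals $0$ or $1$.
We renumber the types of $\cB'$ so that $\Theta$ preserves types.

For a chamber $C'$ with vertices $P_i'$, put
$e(C,C')=\prod_ie(P_i,P_i')$. The rows and columns of this matrix are
again partitions of unity. Denote the row of $C$ by $\Theta(C)$.
Write $C_1\sim_iC_2$ for distinct $i$-adjacent chambers.
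Orthogonality in rows and columns gives
\begin{equation}
\label{eq:panel}
 e(C_1,C_1')e(C_2,C_2')\ne0\quad\Longrightarrow\quad
        (C_1\sim_iC_2\iff C_1'\sim_iC_2').
\end{equation}

\begin{lemma}
\label{lem:gallery}
If $C_0,\dots,C_m$ is a minimal gallery, then each $\Theta(C_k)$ lies
in the von Neumann algebra generated by $\Theta(C_0)$ and $\Theta(C_m)$.
\end{lemma}

\begin{proof}
Let $\mathbf s$ be the type of the gallery, and suppose that
$e(C_0,C_0')e(C_m,C_m')\ne0$. Insert the partitions of unity
$\Theta(C_1),\dots,\Theta(C_{m-1})$ between the two factors.
Some term is nonzero, so \eqref{eq:panel} gives a gallery of type
$\mathbf s$ from $C_0'$ to $C_m'$. By symmetry there is no shorter
gallery. Hence $\mathbf s$ is reduced for $\cB'$, and two chambers of
$\cB'$ are joined by at most one gallery of this type.

The same insertion now shows that, for fixed $C_0',C_m'$, the product
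$$
        e(C_0,C_0')\,e(C_k,X')\,e(C_m,C_m')
$$
is nonzero for at most one $X'$. It is therefore either $0$ or
$e(C_0,C_0')e(C_m,C_m')$. Summing it over $C_0'$ and $C_m'$ gives
$e(C_k,X')$.
\end{proof}

\subsection{Commutativity}

\begin{proposition}
\label{prop:commute}
All the projections $e(P,P')$ commute.
\end{proposition}

\begin{proof}
Each $e(P,P')$ is a sum of projections $e(C,C')$, so it suffices to
treat chambers.

\step{One apartment.}
Let $S$ be the torus in (B2) and $\Sigma$ its apartment. Let $M$ be a
value of $H_S$, and put $z=[H_S=M]$. By Lemma~\ref{lem:fixed}, $z$
commutes with $\Theta(C)$ for $C\in\Sigma$, and
\begin{equation}
\label{eq:apartment}
        [H_S\subseteq P']=\sum_{P\in\Sigma}e(P,P').
\end{equation}
Let $C_1\sim_iC_2$ be chambers of $\Sigma$, and suppose that
$ze(C_1,C_1')\ne0$. Choose $C_2'$ with
$ze(C_1,C_1')e(C_2,C_2')\ne0$. Then $C_1'\sim_iC_2'$.
By \eqref{eq:apartment}, $z$ is not orthogonal to $[H_S\subseteq P']$
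for any vertex $P'$ of $C_2'$, so it lies under these projections.
Using \eqref{eq:apartment} again, we get $ze(X,C_2')=0$ for every
chamber $X\notin\Sigma$. In the sum
$$
        ze(C_1,C_1')=\sum_Xe(C_1,C_1')\,z\,e(X,C_2'),
$$
a nonzero term thus requires $X\in\Sigma$ and $X\sim_iC_1$, that is,
$X=C_2$. Hence $ze(C_1,C_1')\leq ze(C_2,C_2')$.

Fix $C_1\in\Sigma$ and follow galleries in $\Sigma$. For every
$C\in\Sigma$, each nonzero projection $[H_S=M]\,e(C_1,C_1')$ lies under
a single $e(C,C')$. These projections form a partition of unity as
$M$ and $C_1'$ vary. This partition refines every $\Theta(C)$ with
$C\in\Sigma$, so these observables commute.
By equivariance, the same holds in $\gamma\Sigma$ for each
$\gamma\in\Gamma$.

\step{The whole building.}
For a chamber $C$, let $\cC(C)$ be the set of chambers $X$ such that
$\Theta(X)$ commutes with $\Theta(C)$. It is convex by
Lemma~\ref{lem:gallery}. If $C\in\Sigma$, it contains $\gamma\Sigma$
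for all $\gamma\in\Gamma\cap U_C$, so it contains every chamber by
Lemma~\ref{lem:convex}. By equivariance, this holds for all
$C\in\Gamma\Sigma$. Therefore $\cC(C)\supseteq\Gamma\Sigma$ for an
arbitrary chamber $C$. Apply Lemma~\ref{lem:convex} once more.
\end{proof}

\subsection{Rigidity of couplings}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
View the commuting observables $\Theta(P)$ as functions on one standard
measure space. By Proposition~\ref{prop:magic}, Lemma~\ref{lem:adjacent},
and its counterpart, the map $P\mapsto\Theta(P)$ is almost everywhere
a bijection on vertices that preserves adjacency in both directions.
We obtain an $\mathcal F$-valued spectral measure $\nu$ on the Polish
space $\mathcal I$ of isomorphisms $\cB\to\cB'$, with
$$
        (\gamma,\lambda)\nu(Z)=\nu(\lambda Z\gamma^{-1})
$$
for Borel sets $Z\subseteq\mathcal I$.

The intersection of all vertices of $\cB'$ is trivial, so by
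Noetherianity finitely many of them have trivial intersection.
Thus $G'(K')$ is a discrete subgroup of $\operatorname{Aut}(\cB')$.
It acts freely on $\mathcal I$, and $G'(K')\backslash\mathcal I$ is a
standard Borel space. By (G3),
$\varphi\Gamma\varphi^{-1}\subseteq G'(K')$ for every
$\varphi\in\mathcal I$. The quotient map is therefore
$\Gamma\times\Gamma'$-invariant. By \eqref{eq:ergodic}, $\nu$ is
concentrated on one $G'(K')$-orbit, which is countable.

Choose an atom $\varphi$, let $\delta$ be the standard isomorphism
inducing it, and put $p=\nu(\{\varphi\})\in\mathcal F$. Then
$$
        (\gamma,\lambda)p=\nu(\{\lambda\delta(\gamma)^{-1}\varphi\}),
$$
which gives the asserted invariance and orthogonality.
By \eqref{eq:sum}, the projection
$q=\sum_{\lambda\in\Gamma'}\lambda p$ satisfies
$\Tr(p)=\Tr_{\Gamma'}(q)<\infty$.
Put $\Gamma_1=\Gamma\cap\delta^{-1}(\Gamma')$. The projections
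$\gamma q$, $\gamma\in\Gamma/\Gamma_1$, are orthogonal and have equal
trace in the finite algebra $\cM^{\Gamma'}$. Hence $\Gamma_1$ has
finite index in $\Gamma$. By symmetry, $\delta(\Gamma_1)$ has finite
index in $\Gamma'$.
\end{proof}

\section{Group factors}
\label{sec:factors}

A second group generating $L\Gamma$ gives a coupling of $\Gamma$ with
itself. We apply Theorem~\ref{thm:coupling} to this coupling, then
remove the countability assumption and prove the corollary.

\subsection{Superrigidity}

Write $\mathbb T\Gamma$ for the group of unimodular multiples of the
$u_g$, and $\tau$ for the canonical trace. The \emph{height} of
$x\in L\Lambda$ is $h_\Lambda(x)=\max_{s\in\Lambda}|\tau(xv_s^*)|$.

\begin{theorem}[{\cite[Theorem~3.1]{IPV}}]
\label{thm:IPV}
Let $\Gamma,\Lambda$ be countable ICC groups with $L\Gamma=L\Lambda$.
If $\inf_{g\in\Gamma}h_\Lambda(u_g)>0$, then
$w\,\mathbb T\Gamma\,w^*=\mathbb T\Lambda$ for some unitary
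$w\in L\Gamma$.
\end{theorem}

\begin{lemma}
\label{lem:normalizer}
Let $\Gamma_0\leq\Gamma\leq G(K)$, with $\Gamma_0$ Zariski dense.
A unitary $u\in L\Gamma$ with
$u\,\mathbb T\Gamma_0\,u^*\subseteq\mathbb T\Gamma$ belongs to
$\mathbb T\Gamma$.
\end{lemma}

\begin{proof}
Write $uu_gu^*\in\mathbb Tu_{\varphi(g)}$. The moduli of the Fourier
coefficients of $u$ are square-summable and invariant under the action
$x\mapsto\varphi(g)xg^{-1}$ of $\Gamma_0$. If $x,y$ lie in their
support, both have finite orbits. Then $x^{-1}y$ centralizes a
finite-index subgroup of $\Gamma_0$, so $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:superrigid}]
Identify $\cN=L\Gamma=L\Lambda$ by $\pi$. This is a factor, so
$\Lambda$ is ICC and the two traces agree. We must show that
$\mathbb T\Gamma$ and $\mathbb T\Lambda$ are unitarily conjugate.
Assume first that $K$ is countable; then so is $\Lambda$.

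\step{The self-coupling.}
Let $\Delta:\cN\to\cN\ovt\cN$ be given by $\Delta(v_s)=v_s\otimes v_s$.
Let $f$ be the Jones projection and $\mathbb E$ the conditional
expectation onto $\Delta(\cN)$. The group $\Gamma\times\Gamma$ acts by
$\operatorname{Ad}(u_g\otimes u_h)$ on the basic construction
$\cM=\langle\cN\ovt\cN,f\rangle$, and $\Tr(f)=1$.
We have $\mathbb E(x\otimes1)=\tau(x)$, and $(\cN\otimes1)\Delta(\cN)$
is total in $L^2(\cN\ovt\cN)$. Thus $f$ is a fundamental domain for
the first copy of $\Gamma$, and likewise for the second.
The fixed algebra is anti-isomorphic to
$\Delta(\cN)'\cap(\cN\ovt\cN)$, which is $\mathbb C$ because $\Lambda$
is ICC.

Theorem~\ref{thm:coupling} gives a finite-index subgroup
$\Gamma_1\leq\Gamma$, a homomorphism $\delta:\Gamma_1\to\Gamma$, and a
nonzero projection $p$ of finite trace commuting with
$u_g\otimes u_{\delta(g)}$ for all $g\in\Gamma_1$.

\step{Heights.}
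The projections $f_s=(v_s\otimes1)f(v_s\otimes1)^*$, $s\in\Lambda$,
have sum $1$. For $g,h\in\Gamma$,
\begin{equation}
\label{eq:height}
\begin{aligned}
 \|f_t(u_g\otimes u_h)f_s\|_2^2
 &=\|\mathbb E(v_t^*u_gv_s\otimes u_h)\|_2^2\\
 &=\sum_{r\in\Lambda}|\tau(v_t^*u_gv_sv_r^*)|^2\,|\tau(u_hv_r^*)|^2
 \leq h_\Lambda(u_g)^2.
\end{aligned}
\end{equation}
Choose representatives $k$ for $\Gamma/\Gamma_1$, including $1$, and
put $p_k=(u_k\otimes1)p(u_k\otimes1)^*$. Choose a finite
$\Omega\subseteq\Lambda$ such that $f_\Omega=\sum_{s\in\Omega}f_s$
satisfies $\|(1-f_\Omega)p_k\|_2\leq\|p\|_2/4$ for every $k$.
Write $g\in\Gamma$ as $kg_1$ with $g_1\in\Gamma_1$, and put
$U=u_g\otimes u_{\delta(g_1)}$. Then $Up=p_kU$, so \eqref{eq:height}
gives
$$
 |\Omega|\,h_\Lambda(u_g)\geq\|f_\Omega Uf_\Omega p\|_2
 \geq\|f_\Omega p_k\|_2-\|(1-f_\Omega)p\|_2\geq\|p\|_2/2.
$$
Theorem~\ref{thm:IPV} completes the countable case.

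\step{Uncountable fields.}
Call a countable subfield $K_0\subseteq K$ \emph{admissible} if $G$ is
defined over $K_0$, the pair $(K_0,G)$ satisfies the standing
assumptions, $\Gamma_0=\Gamma\cap G(K_0)$ is big, and
$L\Gamma_0=L\Lambda_0$ for a subgroup $\Lambda_0\leq\Lambda$.
Every countable subset of $K$ lies in an admissible field.

To see this, start with a countable perfect subfield of infinite
transcendence degree that contains the subset. Choose it so that $G$
is defined over it, the torus in (B2) is split over it, and it contains
the entries of countably many elements witnessing (B2) and (B3).
Given such a field $k$, enlarge it to a countable perfect field
containing:
\begin{itemize}
\item a numerator and a denominator in $R$ for each element of $k$;
\item for each connected unipotent $k$-subgroup $V$, a nonzero
$a\in R$ with $V(aR)\subseteq\Gamma$;
\item the entries of all elements of $\Gamma$ in the Fourier support of
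$v_s$, for each $s$ in the subgroup of $\Lambda$ generated by the
Fourier supports of the $u_g$ with $g\in\Gamma\cap G(k)$.
\end{itemize}
Iterate and take the union $K_0$. It is admissible, with ring
$R\cap K_0$.

For admissible fields $K_0\subseteq K_1$, denote the corresponding
subgroups by $\Gamma_i,\Lambda_i$. The countable case gives unitaries
$w_i\in L\Gamma_i$ with
$w_i\mathbb T\Gamma_iw_i^*=\mathbb T\Lambda_i$.
By Lemma~\ref{lem:normalizer}, $w_1^*w_0\in\mathbb T\Gamma_1$.
Hence $w_0\mathbb T\Gamma_1w_0^*=\mathbb T\Lambda_1$.
Fix $K_0$ and let $K_1$ vary. The groups $\Gamma_1$ and $\Lambda_1$
exhaust $\Gamma$ and $\Lambda$, so
$w_0\mathbb T\Gamma w_0^*=\mathbb T\Lambda$.
\end{proof}

\subsection{Isomorphisms and automorphisms}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
\step{Group isomorphisms.}
An isomorphism $\varphi:\Gamma\to\Gamma'$ makes $\ell^\infty(\Gamma')$
a factorial coupling, by
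$(\gamma,\lambda)x=\lambda x\varphi(\gamma)^{-1}$.
The projection in Theorem~\ref{thm:coupling} has orthogonal
$\Gamma'$-translates, so it is supported on one point $x$.
It is fixed by $(\gamma,x\varphi(\gamma)x^{-1})$, whence
$\varphi(\gamma)=x^{-1}\delta(\gamma)x$ for all $\gamma$.
Thus $\varphi$ is the restriction of a standard isomorphism.
Together with Theorem~\ref{thm:superrigid} and
Lemma~\ref{lem:normalizer}, this proves (2), and (1) for $t=1$.

\step{Amplifications.}
An isomorphism $L\Gamma\simeq(L\Gamma')^t$ gives a bimodule
$\mathcal H$ on which the two factors are each other's commutants,
with dimensions $t^{-1}$ over $L\Gamma$ and $t$ over $L\Gamma'$.
Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor, and let
both groups act by conjugation on the first factor of
$\cM=B(\mathcal H)\ovt\mathcal R$.
As a module over $L\Gamma\ovt\mathcal R^{\mathrm{op}}$, the space
$\mathcal H\otimes L^2(\mathcal R)$ is isomorphic to
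$\ell^2(\Gamma)\otimes\mathcal K$, where $\mathcal K$ is a right
$\mathcal R$-module of dimension $t^{-1}$.
Hence $\Gamma$ has a fundamental domain of trace $t^{-1}$.
Similarly, $\Gamma'$ has one of trace $t$. The fixed algebra is
$1\otimes\mathcal R$, so the coupling is factorial.

Take $p$ from Theorem~\ref{thm:coupling}. The projection
$\sum_{\lambda\in\Gamma'}\lambda p$ lies in $L\Gamma\otimes1$ and
commutes with a finite-index subgroup of $\Gamma$, so it is $1$.
By \eqref{eq:sum}, $\Tr(p)=t$. By symmetry $\Tr(p)=t^{-1}$, and $t=1$.

\step{Rings.}
In (3), part (1) gives a field isomorphism $\sigma:K\to K'$ and an
isomorphism ${}^\sigma G\simeq G'$ carrying $E(D)$ onto $E'(D')$.
Put $R=D^\theta$ and $R'=D'^{\theta'}$; both are integrally closed.
The adjoint eigenvalues of elements of $E(D)$ are integral over $R$,
so those of $E'(D')$ are integral over $\sigma(R)$.
Let $\beta$ be a long root of the split subgroup of $G'$ fixed by the
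diagram automorphism. For $a\in R'$, the element
$x_\beta(a)x_{-\beta}(1)\in E'(D')$ has adjoint eigenvalues
$\mu^{\pm2}$, where $\mu+\mu^{-1}=2+a$. Hence $a\in\sigma(R)$, and
$\sigma(R)=R'$ by symmetry. Finally, $D$ is the integral closure of
$R$ in the minimal splitting field of $G$, and likewise for $D'$.
\end{proof}

\end{document}
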